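\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Quasi-Polynomial Localization Length on the Strip for Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

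\begin{document}

\begin{abstract}
We study the Anderson model on a strip of width $W$ with an arbitrary non-degenerate single-site law, such as a Bernoulli law. We show that the smallest positive Lyapunov exponent is at least $\exp(-C\log^2W)$ outside a set of energies of polynomially small measure. The best published bound, due to Bourgain, is $\exp(-CW\log^4W)$ and requires a bounded density. Our estimate follows from a Green's function bound for real symmetric block tridiagonal matrices with bounded hopping, in which no diagonal entry is determined by the other entries. It needs no regularity, independence or stationarity. The proof compares a martingale upper bound for the averaged reflection caused by one slice with a lower bound for its rank, obtained by subharmonicity in the energy.
\end{abstract}

\maketitle

\section{Introduction}

The Anderson model on a strip of width $W$ is localized however weak the disorder is. The theory of Furstenberg and Goldsheid--Margulis \cite{GM} shows that none of its $2W$ Lyapunov exponents vanishes. Klein, Lacroix and Speis \cite{KLS} deduced that eigenfunctions decay at least at the rate of the smallest positive exponent $L_W$. These results cover Bernoulli potentials, but they say nothing about the dependence on $W$.

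It is conjectured that $L_W\geq c/W$; see \cite{BGV}. Drogin \cite{Drogin} recently proved this for the block Anderson model, where each slice carries a full GOE matrix. His method uses the smoothness of the law of a product of transfer matrices, and he points out that it gives nothing for finitely supported laws. For the Anderson model itself, Bourgain \cite{Bourgain} proved $L_W\geq\exp(-CW\log^4W)$ when the potential has a bounded density. We know of no published explicit bound for Bernoulli potentials.

Here we prove a quasi-polynomial bound, at most energies, for every non-degenerate law.

\subsection{Main Results}
Let $\Gamma$ be a graph on $W$ vertices with adjacency matrix $A_\Gamma$, and let $(v_{n,j})$ be independent with common law $\mu$. The Anderson model on $\Z\times\Gamma$ is
\begin{equation}\label{eq:anderson}
(H\psi)_n=\psi_{n-1}+A_n\psi_n+\psi_{n+1},\qquad A_n=A_\Gamma+\diag(v_{n,1},\dots,v_{n,W}).
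\end{equation}
The strip is the case where $\Gamma$ is a path. If $\int\log(1+|v|)\,d\mu<\infty$, then for each $E\in\R$ the Lyapunov exponents
\[
L_k(E)=\lim_{N\to\infty}\frac1N\log\sigma_k(T_N\cdots T_1),\qquad T_n=\begin{pmatrix}E-A_n&-I\\ I&0\end{pmatrix},
\]
exist almost surely and are deterministic. Here $\sigma_k$ is the $k$-th largest singular value. The smallest non-negative exponent is $L_W(E)$. We measure sets of energies with the Cauchy law
\[
\m(dE)=\frac{dE}{\pi(1+E^2)},
\]
which is comparable to Lebesgue measure on bounded intervals.

\begin{theorem}\label{thm:lyap}
Suppose $\mu$ is not a point mass and $\int\log(1+|v|)\,d\mu<\infty$. There is $C=C(\mu)$ such that for every $W\geq1$, every graph $\Gamma$ on $W$ vertices and every $\delta\in(0,\frac12]$,
\[
\m\Big\{E:\ L_W(E)<\exp\big(-C\log^2(W/\delta)\big)\Big\}\leq\delta .
\]
\end{theorem}

\begin{corollary}\label{cor:loc}
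Let $\mu$ be as in Theorem \ref{thm:lyap}. There is $C=C(\mu)$ such that the following hold.
\begin{enumerate}
\item For Lebesgue almost every $E$, the strip of width $W$ has $L_W(E)\geq W^{-C\log W}$ for all sufficiently large $W$.
\item Suppose $\Gamma$ is connected, $W\geq2$, $p\geq1$, and $\int|v|^s\,d\mu<\infty$ for some $s>0$. There is a deterministic set $\mathcal B$ with $\m(\mathcal B)\leq W^{-p}$ such that, almost surely, every eigenfunction of \eqref{eq:anderson} with eigenvalue outside $\mathcal B$ satisfies
\[
\limsup_{|n|\to\infty}\frac1{|n|}\log\|\psi_n\|\leq-W^{-Cp^2\log W}.
\]
\end{enumerate}
\end{corollary}

Theorem \ref{thm:lyap} comes from a finite-volume estimate for a much larger class. Consider a random real symmetric matrix with $W\times W$ blocks,
\begin{equation}\label{eq:H}
H=\begin{pmatrix}A_1&B_1^T&&\\ B_1&A_2&\ddots&\\ &\ddots&\ddots&B_{N-1}^T\\ &&B_{N-1}&A_N\end{pmatrix}.
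\end{equation}

\begin{assumption}\label{ass}
The following hold almost surely, for some $\kappa\in(0,\frac12]$.
\begin{enumerate}
\item $\|B_n\|\leq1$ for all $n$.
\item For every diagonal entry $v$ of $H$, the conditional law of $v$ given all other entries of $H$ gives mass at most $1-\kappa$ to every open interval of length $2\kappa$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:green}
There is an absolute constant $C$ with the following property. For all $W\geq1$ and $\kappa,\delta\in(0,\frac12]$ there is a length
\[
1\leq\xi\leq\exp\Big(C\log^2\frac W{\kappa\delta}\Big)
\]
such that, whenever $N\geq\xi$ and $H$ satisfies Assumption \ref{ass} with constant $\kappa$,
\begin{equation}\label{eq:main}
\int\E\log^+\Big(e^{N/\xi}\,\big\|(H-E)^{-1}(N,1)\big\|\Big)\,\m(dE)\leq\delta\,\frac N\xi .
\end{equation}
In particular, $\|(H-E)^{-1}(N,1)\|\leq e^{-N/(2\xi)}$ outside a set of $\mathbb P\otimes\m$ measure at most $2\delta$.
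\end{theorem}

\subsection{Examples and Discussion}
Assumption \ref{ass} holds for any deterministic real symmetric band matrix with off-diagonal entries at most $1/W$ in size, plus independent non-degenerate diagonal entries of a fixed law. The hopping blocks may be singular. Since $\xi$ depends on $\kappa$ only through $\log\kappa$, factors polynomial in $W$ can be absorbed by rescaling. Thus the theorem also covers band matrices and block Anderson models with Bernoulli entries.

The potential may be strongly correlated. For instance, it may be a multiple of the spins of an Ising model on $\Z\times\Gamma$ at any positive temperature, if $\Gamma$ has bounded degree. The proof of Theorem \ref{thm:lyap} applies unchanged to ergodic potentials that satisfy Assumption \ref{ass} and the logarithmic moment condition.

Some energies must be excluded in Theorem \ref{thm:green}. Let each block consist of a hub $h_n$ and $W-1$ further sites. Join each of these sites to $h_n$, and to $h_{n+1}$ if $n<N$, with hopping $W^{-1/2}$. Take the diagonal entries independent and uniform on $\{0,1\}$. With probability at least $1-N2^{1-W}$, every block contains a non-hub site with zero potential, and then $H\psi=\delta_{h_1}$ is solvable. The equations at those sites force every solution to vanish on the hubs. The equations at the hubs then force the sum of $\psi$ over each block to be $\pm W^{1/2}$. Since $(H-E)^{-1}\delta_{h_1}$ converges to a solution as $E\to0$, we get $\liminf_{E\to0}\|(H-E)^{-1}(N,1)\|\geq1$, even for $N$ exponentially large in $W$.

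Our results fall short of the conjecture in two ways. We do not obtain a power of $W$. We also do not know whether the exceptional energies can be removed for the Anderson model, and we do not control the density of states they carry. Bourgain's bound, by contrast, holds at every energy.

\subsection{Proof Sketch}
Call a singular direction of the corner block $(H-E)^{-1}(N,1)$ an \emph{open channel} if its singular value exceeds a fixed negative power of $W$. We show that the mean number of open channels drops by a factor $3/4$ when the length is multiplied by $W^C$. After $C\log W$ such steps almost none remain.

Attach an absorbing lead to the first block, and let $G$ be the resulting resolvent. Then $G(1,1)$ is a contraction which describes the reflected wave. If the matrix is revealed from left to right, the conditional expectations of $G(1,1)$ form a bounded martingale. So at most depths $c$, changing the potential on slice $c$ hardly changes the conditional expectation. We call this change the \emph{echo} of slice $c$.

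On the other hand, a wave that reaches slice $c$ is partly reflected by such a change. The difficulty is that averaging over the unrevealed part could cancel this reflection. To rule this out we observe the echo from a nearby slice, at distance about $\ell$ from $c$, and we move the energy into the upper half-plane. There the unrevealed part is invisible, the echo is an explicit sum of rank-one matrices, and its rank is at least the number of open channels. The logarithm of a product of top singular values is subharmonic in the energy. Hence most of this rank survives near the real axis, on average over $E$.

The echo is a symmetric bilinear form on the $r$ channels that are open at length $\ell$. It nearly vanishes on the $q$ channels that are open at the long length, but its rank is almost $q$ or more. A form of rank $p$ on an $r$-dimensional space vanishes only on subspaces of dimension at most $r-p/2$. This gives, roughly, $q\leq\frac23r$.

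\subsection{Related Work}

\textit{The Anderson model on the strip.}
Localization for singular laws is due to Carmona--Klein--Martinelli \cite{CKM} for $W=1$ and to \cite{KLS} for general $W$. Macera and Sodin \cite{MS} gave a shorter proof and extended the result. The closest quantitative work is \cite{Bourgain}. Binder, Goldstein and Voda \cite{BGV} bound the sum of the non-negative exponents for bounded densities. Schulz-Baldes \cite{SB} computes $L_W$ perturbatively at fixed $W$ and weak disorder.

\textit{Band matrices and block models.}
Polynomial localization lengths are known when each slice carries of order $W^2$ random entries with a density. See \cite{Schenker,DroginRBM} for band matrices and \cite{Drogin,Yin} for the block Anderson model. The bound of \cite{Drogin} covers all gaps between exponents. Our method sees only the central gap $2L_W$.

\textit{Analyticity in the energy.}
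That non-determinism forces positive exponents at almost every energy is the theme of Kotani theory; see \cite{KS,Damanik} for strips. Our hypothesis is stronger than the one used there, and our conclusion is quantitative. Subharmonicity has been used to bound Lyapunov exponents and the density of states since Herman \cite{Herman} and Craig--Simon \cite{CS}. Bounds outside small sets of energies appear in Shamis--Spencer \cite{SS}. Absorbing leads, bounded scattering matrices and a sub-mean-value argument also appear in the preprint \cite{OAI} on pure point spectrum in $\Z^2$, for uniformly distributed potentials. Our a priori bounds are the standard ones of \cite{CT,AM}, and Lemma \ref{lem:phases} uses an inequality of Mahler \cite{Mahler}.

\subsection{Conventions and Use of Constants}
In Sections \ref{sec:green}--\ref{sec:scales}, $C$ denotes an absolute constant that may change from line to line. In these sections we fix $W$, $\kappa$, a height $\eta_0\in(0,1]$, and an integer
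\[
K\geq K_0(W/\kappa)^{20},\qquad\text{and we put}\quad\eps=K^{-1/4}.
\]
Here $K_0$ is a sufficiently large absolute constant. Thus any fixed multiple of $W^4K^{-1/2}$ is at most $\eps$. No estimate depends on $\eta_0$. The numerical exponents are not optimized.

For a non-negative random function $F$ on the upper half-plane $\C_+$ we write
\[
\av F_\eta=\int\E F(E+i\eta)\,\m(dE),\qquad\av F=\av F_{\eta_0}.
\]
The symbol $\|\cdot\|$ is the operator norm, and $X^T$ is the transpose without conjugation. For an interval $I$ of block indices, $H_I$ is the restriction of $H$ to $I$. If $H$ satisfies Assumption \ref{ass}, so does $H_I$, since conditioning on fewer entries averages the conditional laws.

\section{Estimates for Green's Functions}\label{sec:green}

\subsection{Counting Singular Values}
For $X\in\C^{W\times W}$ and $\theta>0$ define
\[
\rk(X,\theta)=\#\{i:\sigma_i(X)>\theta\},\qquad
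\Phi(X,\theta)=\sum_i\log^+\frac{\sigma_i(X)}\theta=\max_{0\leq k\leq W}\log\frac{\|\wedge^kX\|}{\theta^k}.
\]
Both are non-increasing in $\theta$. We freely use $\sigma_i(ZXZ')\leq\|Z\|\,\sigma_i(X)\,\|Z'\|$ and $|\sigma_i(X)-\sigma_i(Y)|\leq\|X-Y\|$. The two formulas for $\Phi$ give
\begin{gather}
\Phi(XY,\theta\theta')\leq\Phi(X,\theta)+\Phi(Y,\theta'),\label{eq:submult}\\
|\Phi(X,\theta)-\Phi(Y,\theta)|\leq W\|X-Y\|/\theta,\label{eq:lip}
\end{gather}
and, for $\theta<\theta'$,
\begin{equation}\label{eq:compare}
\rk(X,\theta')\log\frac{\theta'}\theta\leq\Phi(X,\theta)\leq\rk(X,\theta)\log\frac{\theta'}\theta+\Phi(X,\theta').
\end{equation}

\begin{lemma}\label{lem:subh}
Let $X(z)$ be a matrix function that is analytic on $\C_+$ and bounded on $\{\im z\geq\eta_0\}$. For all $\theta,\eta>0$,
\[
\int\Phi\big(X(E+i\eta_0+i\eta),\theta\big)\,\m(dE)\leq(1+\eta)\int\Phi\big(X(E+i\eta_0),\theta\big)\,\m(dE).
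\]
\end{lemma}

\begin{proof}
The function $\Phi(X(z),\theta)$ is a maximum of logarithms of norms of analytic functions. It is therefore subharmonic, and it is continuous and bounded on $\{\im z\geq\eta_0\}$. So it is at most its Poisson integral over the line $\im z=\eta_0$. Let $p_y(E)=y/\pi(E^2+y^2)$. Then $\m$ has density $p_1$, and $p_1*p_\eta=p_{1+\eta}\leq(1+\eta)p_1$.
\end{proof}

\subsection{Basic Estimates}
Let $H$ be as in \eqref{eq:H} with $\|B_n\|\leq1$, and let $P_1$ be the projection onto the first block. We let $\cH$ denote either $H$ or $H-iP_1$, and we call the term $-iP_1$ the \emph{lead}. For $z\in\C_+$ put
\[
G_I=(\cH_I-z)^{-1},\qquad\tau_{[a,b]}=(H_{[a,b]}-z)^{-1}(b,a).
\]
The corner block $\tau$ is always defined without the lead. It equals $G_{[a,b]}(b,a)$ if $a>1$. Since $H$ is real symmetric, $G_I(m,n)^T=G_I(n,m)$. A \emph{Green block} is a function of the form $z\mapsto G_I(m,n)$.

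\begin{lemma}\label{lem:apriori}
The following hold for every such $H$.
\begin{enumerate}
\item $\|G_I\|\leq1/\im z$. If $0<\eta\leq1$ and $\im z\geq\eta$, then $\|G_I(m,n)\|\leq2\eta^{-1}e^{-\eta|m-n|/8}$.
\item If the lead is present and $1\in I$, then $\|G_I(1,1)\|\leq1$.
\item Let $X$ be a Green block, or its average over some probability law for $H$. Then $\int\|X(E+i\eta)\|^{1/2}\,\m(dE)\leq6W^2$ for all $\eta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=G_Iu$. Taking imaginary parts in $\psi^*u=\psi^*(\cH_I-z)\psi$ gives $\im u^*G_Iu\geq\im z\,\|\psi\|^2$. With the lead, the right side has the additional term $\|P_1\psi\|^2$. This proves (2) and the first bound in (1). Conjugation by $e^{\pm\eta n/8}$ changes $\cH_I$ by at most $2\sinh(\eta/8)\leq\eta/2$ in norm, which gives the second bound.

For (3), let $u\neq0$ and let $F(z)$ be $u^*G_Iu$ or its average. Then $F$ is analytic, $\im F>0$, and $|F|\leq\|u\|^2/\im z$. The function $\operatorname{Re}\sqrt{-iF}$ is harmonic, bounded on $\{\im z\geq\eta\}$, and at least $(|F|/2)^{1/2}$. By the Poisson formula at $i+i\eta$,
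\[
\int|F(E+i\eta)|^{1/2}\,\m(dE)\leq\sqrt2\,\|u\|.
\]
By polarization, each entry of $X$ is a combination of four such functions with $\|u\|\leq2$ and coefficients of modulus $1/4$. The square root of its modulus thus has integral at most $4\sqrt2$. Now sum over the $W^2$ entries.
\end{proof}

By Markov's inequality and $\log^+x\leq2\sqrt x$, a bound $\int\|X\|^{1/2}d\m\leq\Lambda$ implies
\begin{equation}\label{eq:tame}
\m\{\|X\|>K\}\leq\Lambda K^{-1/2},\qquad\int\Phi(X,K)\,d\m\leq2W\Lambda K^{-1/2}.
\end{equation}

\subsection{Factorization}
Cut $I=[p,q]$ into $I_-=[p,c]$ and $I_+=[c+1,q]$. For $n\leq c<m$, the resolvent identity gives
\begin{equation}\label{eq:R1}
G_I(m,n)=-G_{I_+}(m,c+1)B_cG_I(c,n)=-G_I(m,c+1)B_cG_{I_-}(c,n).
\end{equation}
For $m,n\leq c$ it gives
\begin{equation}\label{eq:R2}
\begin{aligned}
G_I(m,n)-G_{I_-}(m,n)&=-G_{I_-}(m,c)B_c^TG_I(c+1,n)\\
&=G_{I_-}(m,c)B_c^TG_I(c+1,c+1)B_cG_{I_-}(c,n).
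\end{aligned}
\end{equation}
Applying \eqref{eq:R1} twice, we get, for $p\leq n<a\leq b<m\leq q$,
\begin{equation}\label{eq:R3}
G_I(m,n)=G_I(m,b+1)B_b\;\tau_{[a,b]}\;B_{a-1}G_{[p,b]}(a-1,n).
\end{equation}

For random matrix functions $X$ and $Y$, write $X\preceq Y$ if
\[
\av{\rk(X,K^5\theta)}_\eta\leq\av{\rk(Y,\theta)}_\eta+\eps\qquad\text{for all }\theta,\eta>0.
\]

\begin{lemma}\label{lem:factor}
Let $H$ be random with $N$ blocks and $\|B_n\|\leq1$.
\begin{enumerate}
\item If $n<a\leq b<m$ lie in $I$, then $G_I(m,n)\preceq\tau_{[a,b]}$.
\item If $a\leq c$ and $[a-2,c+2]\subset I$, then $\tau_{[a-1,c+1]}\preceq G_I(c,a)$.
\item If the lead is present and $1<c\leq N$, then $\tau_{[1,N]}\preceq B_{c-1}G_{[1,c-1]}(c-1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we write $X=ZYZ'$, where $Z$ and $Z'$ involve at most six Green blocks, and $\|Z\|\|Z'\|\leq K^5$ when those blocks have norm at most $K$. This suffices. Indeed, by Lemma \ref{lem:apriori}(3) and \eqref{eq:tame} the remaining set has measure at most $36W^2K^{-1/2}$, and $\rk\leq W$ there.

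Part (1) is \eqref{eq:R3}. For (2), let $I=[p,q]$, $I'=[p,c+1]$ and $J=[a-1,c+1]$. The first line of \eqref{eq:R2} and its mirror image give
\begin{align*}
G_{I'}(c+1,a)&=G_I(c+1,a)+G_{I'}(c+1,c+1)B_{c+1}^TG_I(c+2,a),\\
\tau_J&=G_{I'}(c+1,a-1)+G_{I'}(c+1,a-2)B_{a-2}^TG_J(a-1,a-1).
\end{align*}
By \eqref{eq:R1}, the blocks $G_I(c+1,a)$ and $G_I(c+2,a)$ have the form $-(\text{Green block})B_cG_I(c,a)$. Likewise $G_{I'}(c+1,a-1)$ and $G_{I'}(c+1,a-2)$ have the form $-G_{I'}(c+1,a)B_{a-1}(\text{Green block})$. So $\tau_J=ZG_I(c,a)Z'$, with $\|Z\|,\|Z'\|\leq K+K^2$ when the Green blocks have norm at most $K$.

For (3), the resolvent identity for the lead and \eqref{eq:R1} give
\[
\tau_{[1,N]}=-G_{[1,N]}(N,c)\;B_{c-1}G_{[1,c-1]}(c-1,1)\;\big(I-i(H-z)^{-1}(1,1)\big).\qedhere
\]
\end{proof}

The quantity we track across scales is the mean number of open channels,
\[
\n(\ell,\theta)=\sup\av{\rk(\tau_{[1,\ell]},\theta)}.
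\]
The supremum is over all random $H$ with $\ell$ blocks that satisfy Assumption \ref{ass} with our fixed $W$ and $\kappa$. It bounds $\av{\rk(\tau_J,\theta)}$ for every interval $J$ of length $\ell$ inside a longer such matrix.

\begin{lemma}\label{lem:concat}
Let $k,\ell\geq1$ and $0<\theta<1$. If $H$ has $N>k(\ell+1)$ blocks and satisfies Assumption \ref{ass}, then
\[
\av{\Phi\big(\tau_{[1,N]},K^{k+1}\theta^k\big)}\leq k\log(K/\theta)\,\n(\ell,\theta)+k\eps .
\]
\end{lemma}

\begin{proof}
The intervals $J_i=[(i-1)(\ell+1)+2,\,i(\ell+1)]$, $1\leq i\leq k$, have length $\ell$ and are separated by single blocks. Using \eqref{eq:R3} $k$ times with $\cH=H$, we get
\[
\tau_{[1,N]}=Z_k\tau_{J_k}Z_{k-1}\cdots Z_1\tau_{J_1}Z_0,
\]
where each $Z_i$ is a Green block multiplied by hopping blocks. By \eqref{eq:submult} and \eqref{eq:compare},
\[
\Phi\big(\tau_{[1,N]},K^{k+1}\theta^k\big)\leq\sum_{i=1}^k\Big(\rk(\tau_{J_i},\theta)\log\frac K\theta+\Phi(\tau_{J_i},K)\Big)+\sum_{i=0}^k\Phi(Z_i,K).
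\]
By \eqref{eq:tame}, each of the $2k+1$ terms $\Phi(\cdot,K)$ has mean at most $12W^3K^{-1/2}\leq\eps/3$.
\end{proof}

\section{The Echo of a Slice}\label{sec:echo}

In this section we fix integers $1\leq\ell\leq e^K$ and $N\geq K^{7000}\ell$, and a random $H$ with $N$ blocks that satisfies Assumption \ref{ass}. We take $\cH=H-iP_1$ and write $G=G_{[1,N]}$. Put
\[
\eta=\frac{K^{-110}}{\ell},\qquad\ell'=K^{112}\ell,\qquad\mathcal C=\{2k\ell':1\leq k\leq K^{6602}\}.
\]
For $c\in\mathcal C$ set $a=c-\ell-2$ and $b=c+\ell'$. Then $3\leq a<c$ and $c+2\leq b<N$. We will change the potential on slice $c$, observe the effect at slices $1$ and $a$, and average over everything beyond slice $b$.

Let $\omega=H_{[1,b]}$ and $\bar G(\omega)=\E[G\mid\omega]$. We define $\bar G$ through a regular conditional distribution, so that it is an average of resolvents of matrices that extend $\omega$.

Let $v_j$ be the $j$-th diagonal entry of $A_c$, and let $\nu_j$ be its conditional law given the other entries of $\omega$. Assumption \ref{ass} gives $\nu_j\{v:|v-v_j|\geq\kappa\}\geq\kappa$. Given $H$, draw $v_j'$ from $\nu_j$ conditioned on this set. Let $\omega^j$ be $\omega$ with $v_j$ replaced by $v_j'$. Finally let $\zeta_1,\dots,\zeta_W$ be uniform on the unit circle, and independent of each other and of everything else. For a function $f$ of $\omega$ define
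\[
\cD f=\sum_{j=1}^W\zeta_j\big(f(\omega^j)-f(\omega)\big).
\]
The \emph{echo} observed at slice $n$ is
\[
\cE_n(z)=\cD\big(\bar G(n,n)\big).
\]
The auxiliary variables do not depend on $z$, and $\E$ now includes them. Thus $\cE_n$ is analytic on $\C_+$, and Lemma \ref{lem:apriori} gives
\begin{equation}\label{eq:echo-tame}
\|\cE_n(z)\|\leq\frac{2W}{\im z},\qquad\av{\|\cE_n\|^{1/2}}\leq12W^3.
\end{equation}

The two main estimates say that the distant echo $\cE_1$ is small for some $c$, while the nearby echo $\cE_a$ has large rank for every $c$.

\begin{proposition}\label{prp:upper}
There is $c\in\mathcal C$ with $\av{\rk(\cE_1,K^{-3300})}\leq\eps$.
\end{proposition}

\begin{proposition}\label{prp:lower}
Let $q=\av{\rk(\tau_{[1,N]},K^{-100})}$. For every $c\in\mathcal C$,
\[
\av{\rk(\cE_a,K^{-3000})}\geq0.9\,q-C\eps .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prp:upper}}
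Fix $z$ and let $R_n=\E[G(1,1)\mid H_{[1,n]}]$. This is a martingale, and $\|R_n\|_{HS}^2\leq W$ by Lemma \ref{lem:apriori}(2). The intervals $(c-1,c+\ell']$, $c\in\mathcal C$, are disjoint. Orthogonality of martingale increments therefore gives
\begin{equation}\label{eq:mart}
\sum_{c\in\mathcal C}\E\|R_{c+\ell'}-R_{c-1}\|_{HS}^2\leq W.
\end{equation}

Fix $c$, and let $\tilde\omega^j$ be obtained from $\omega$ by resampling $v_j$ from $\nu_j$ without conditioning. Then $\tilde\omega^j$ has the same law as $\omega$, and $R_{c-1}$ takes the same value on both. The law of $v_j'$ has density at most $1/\kappa$ with respect to $\nu_j$. Averaging first over the $\zeta_j$, we get
\begin{align*}
\E\|\cE_1\|_{HS}^2&=\sum_j\E\|R_b(\omega^j)-R_b(\omega)\|_{HS}^2\\
&\leq\frac1\kappa\sum_j\E\|R_b(\tilde\omega^j)-R_b(\omega)\|_{HS}^2\leq\frac{4W}\kappa\,\E\|R_b-R_{c-1}\|_{HS}^2 .
\end{align*}
Now sum over $c$, use \eqref{eq:mart}, and integrate over $E$ with $z=E+i\eta_0$. Some $c\in\mathcal C$ has
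\[
\av{\|\cE_1\|_{HS}^2}\leq\frac{4W^2}{\kappa K^{6602}}\leq K^{-6601}.
\]
The proposition follows since $\rk(X,\theta)\leq\theta^{-2}\|X\|_{HS}^2$. \qed

\subsection{Proof of Proposition \ref{prp:lower}}
We first work at the height $\eta_1=\eta_0+\eta$. This height is small enough that open channels still cross from $a$ to $c$.

\begin{claim}\label{cl:cross}
$\av{\rk(G(c,a),K^{-111})}_{\eta_1}\geq q-3\eps$.
\end{claim}

\begin{proof}
Let $J=[a-1,c+1]$, which has length $\ell+5\leq6\ell$. Lemma \ref{lem:factor}(1), applied without the lead, gives
\[
\av{\rk(\tau_J,K^{-105})}\geq q-\eps .
\]
Let $(E_k,\phi_k)$ be an orthonormal basis of eigenpairs of $H_J$, and put $w_k=\|\phi_k(a-1)\|\,\|\phi_k(c+1)\|$. Then $\sum_kw_k\leq W$ by Cauchy--Schwarz. The spectral theorem gives
\[
\|\tau_J(E+i\eta_1)-\tau_J(E+i\eta_0)\|\leq\eta\sum_k\frac{w_k}{(E_k-E)^2}.
\]
The energies within $1/(K\ell)$ of some $E_k$ have Lebesgue measure at most $12W/K$. Over the other energies, the right side has Lebesgue integral at most $2WK\ell\eta=2WK^{-109}$. So the left side is at most $K^{-106}$ outside a set of measure $14W/K$. Since $\rk\leq W$, this gives
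\[
\av{\rk(\tau_J,K^{-106})}_{\eta_1}\geq q-2\eps .
\]
Now apply Lemma \ref{lem:factor}(2) at height $\eta_1$.
\end{proof}

The height $\eta_1$ is also large enough that the average over the blocks beyond $b$ has no effect.

\begin{claim}\label{cl:direct}
$\av{\Phi(\cE_a,K^{-3000})}_{\eta_1}\geq2776\,(q-4\eps)\log K-\eps$.
\end{claim}

\begin{proof}
Let $\im z=\eta_1$. Let $G^j$ be the resolvent obtained from $G$ by replacing $v_j$ with $v_j'$ and keeping all other entries of $H$. Consider the unaveraged echo
\[
X=\sum_j\zeta_j\big(G^j(a,a)-G(a,a)\big).
\]
By \eqref{eq:R2} and Lemma \ref{lem:apriori}(1), every realization of the matrix satisfies
\[
\|G(a,a)-G_{[1,b]}(a,a)\|\leq4\eta^{-3}e^{-\eta\ell'/4}\leq e^{-K}.
\]
Here we used $\eta\ell'=K^2$ and $\eta^{-1}\leq K^{110}e^K$. So both $X$ and $\cE_a$ are within $2We^{-K}$ of $\cD\big(G_{[1,b]}(a,a)\big)$. By \eqref{eq:lip},
\begin{equation}\label{eq:close}
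\big|\Phi(X,K^{-3000})-\Phi(\cE_a,K^{-3000})\big|\leq4W^2e^{-K}K^{3000}\leq\eps .
\end{equation}

The rank-one perturbation formula and the symmetry of $G$ give
\[
X=-G(c,a)^T\diag(\zeta_jt_j)\,G(c,a),\qquad t_j=\Big(\frac1{v_j'-v_j}+G(c,c)_{jj}\Big)^{-1}.
\]
If $\|G(c,c)\|\leq K$, then $|t_j|\geq(\kappa^{-1}+K)^{-1}\geq1/(2K)$ for all $j$. In that case Lemma \ref{lem:phases} and $2W^2\leq K$ give
\[
\E_\zeta\Phi(X,K^{-3000})\geq\rk\big(G(c,a),K^{-111}\big)\log\frac{K^{3000-222}}{2KW^2}\geq2776\,\rk\big(G(c,a),K^{-111}\big)\log K.
\]
The set where $\|G(c,c)\|>K$ has measure at most $6W^2K^{-1/2}\leq\eps/W$. The claim follows from Claim \ref{cl:cross} and \eqref{eq:close}.
\end{proof}

We now descend to height $\eta_0$. Lemma \ref{lem:subh}, applied to each realization of $\cE_a$, gives
\[
\av{\Phi(\cE_a,K^{-3000})}_{\eta_1}\leq(1+\eta)\av{\Phi(\cE_a,K^{-3000})}.
\]
By \eqref{eq:compare}, \eqref{eq:tame} and \eqref{eq:echo-tame},
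\[
\av{\Phi(\cE_a,K^{-3000})}\leq3001\av{\rk(\cE_a,K^{-3000})}\log K+24W^4K^{-1/2}.
\]
Combine these two bounds with Claim \ref{cl:direct}. Since $2776\geq0.9\cdot3001(1+\eta)$, the proposition follows. \qed

\section{Counting Channels Across Scales}\label{sec:scales}

The goal of this section is to show that almost no channel is open at a quasi-polynomial length.

\begin{proposition}\label{prp:closed}
There is an integer $\ell_*$ depending only on $K$, with $K\leq\ell_*\leq\exp(C\log^2K)$, such that $\n(\ell_*,K^{-100})\leq C\eps$.
\end{proposition}

The two estimates on the echo give one step of the induction.

\begin{lemma}\label{lem:step}
If $1\leq\ell\leq e^K$ and $N\geq K^{7000}\ell$, then
\[
\n(N,K^{-100})\leq0.7\,\n(\ell,K^{-4000})+C\eps .
\]
\end{lemma}

\begin{proof}
Fix $H$ and use the notation of Section \ref{sec:echo}, with $c$ given by Proposition \ref{prp:upper}. For $n\in\{1,a\}$ let $S_n=B_{c-1}G_{[1,c-1]}(c-1,n)$. By \eqref{eq:R2},
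\[
G(n,n)=G_{[1,c-1]}(n,n)+S_n^TG(c,c)S_n .
\]
The matrices $S_n$ and $G_{[1,c-1]}$ are functions of $\omega$ that do not involve $A_c$. We may therefore take the conditional expectation and apply $\cD$. Together with \eqref{eq:R1}, this gives
\[
\cE_1=S_1^T\cE_cS_1,\qquad\cE_a=S_a^T\cE_cS_a,\qquad S_1=S_aU,
\]
where $U=-B_{a-1}G_{[1,a-1]}(a-1,1)$.

By Lemma \ref{lem:apriori}(3), \eqref{eq:tame} and \eqref{eq:echo-tame}, the matrices $S_a$, $U$ and $\cE_c$ have norm at most $K$ outside a set of measure $24W^3K^{-1/2}$. Off this set we apply Lemma \ref{lem:isotropic} with
\[
\Lambda=K,\qquad\alpha=K^{-3000},\qquad\beta=K^{-105},\qquad\theta=K^{-3300}.
\]
On the exceptional set we bound each rank by $W$. We obtain
\begin{multline}\label{eq:frob}
\av{\rk(\cE_a,K^{-3000})}+2\av{\rk(S_1,K^{-105})}\\
\leq\av{\rk(\cE_1,K^{-3300})}+2\av{\rk(S_a,K^{-3300})}+\eps .
\end{multline}

By Proposition \ref{prp:lower} and Lemma \ref{lem:factor}(3), the left side of \eqref{eq:frob} is at least $2.9\,q-C\eps$. The first term on the right is at most $\eps$ by the choice of $c$. The interval $[a+1,c-2]$ has length $\ell$, so Lemma \ref{lem:factor}(1) gives
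\[
\av{\rk(S_a,K^{-3300})}\leq\n(\ell,K^{-3305})+\eps\leq\n(\ell,K^{-4000})+\eps .
\]
Hence $2.9\,q\leq2\,\n(\ell,K^{-4000})+C\eps$. Taking the supremum over $H$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:closed}]
The thresholds on the two sides of Lemma \ref{lem:step} differ, so we first match them. Apply Lemma \ref{lem:concat} with $\theta=K^{-100}$, $k=4001$ and length $K\ell>k(\ell+1)$. The resulting threshold is $K^{1-99k}=K^{-4000}K^{-98k}$. By the first inequality in \eqref{eq:compare},
\[
98k\log K\cdot\n(K\ell,K^{-4000})\leq101k\log K\cdot\n(\ell,K^{-100})+k\eps .
\]
Now apply Lemma \ref{lem:step} with $K\ell$ in place of $\ell$. Since $0.7\cdot\frac{101}{98}<\frac34$, we get
\[
\n(K^{7001}\ell,K^{-100})\leq\tfrac34\,\n(\ell,K^{-100})+C\eps\qquad\text{whenever }K\ell\leq e^K.
\]
Start from $\n(1,K^{-100})\leq W$ and iterate $j=\lceil2\log K\rceil$ times. The final length is $\ell_*=K^{7001j}\leq\exp(C\log^2K)$. In particular $K\ell_*\leq e^K$, so every step is allowed. We conclude that
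\[
\n(\ell_*,K^{-100})\leq(3/4)^jW+C\eps\leq C\eps .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:lyap} and \ref{thm:green} and Corollary \ref{cor:loc}}

\begin{proof}[Proof of Theorem \ref{thm:green}]
Take $K=\lceil K_0(W/\kappa\delta)^{20}\rceil$ and $\xi=4\ell_*$, with $\ell_*$ from Proposition \ref{prp:closed}. Then $\xi$ obeys the stated bound. For $N\geq\xi$ let $k=\lfloor(N-1)/(\ell_*+1)\rfloor$, so that
\[
N/\xi\leq k\leq4N/\xi,\qquad K^{1-99k}\leq e^{-N/\xi}.
\]
Lemma \ref{lem:concat} with $\theta=K^{-100}$ and Proposition \ref{prp:closed} give
\[
\av{\log^+\big(e^{N/\xi}\|\tau_{[1,N]}\|\big)}\leq\av{\Phi\big(\tau_{[1,N]},K^{1-99k}\big)}\leq Ck\eps\log K\leq\delta\,\frac N\xi .
\]
This holds for every $\eta_0\in(0,1]$, with the same $\xi$. For each realization of $H$ and all but finitely many $E$, we have $\tau_{[1,N]}(E+i\eta_0)\to(H-E)^{-1}(N,1)$ as $\eta_0\to0$. Fatou's lemma gives \eqref{eq:main}. The last assertion follows from Markov's inequality.
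\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lyap}]
Since $\mu$ is not a point mass, the restrictions $H_{[1,N]}$ of \eqref{eq:anderson} satisfy Assumption \ref{ass} with some $\kappa=\kappa(\mu)$. Let $\xi$ be given by Theorem \ref{thm:green} with $\delta/2$ in place of $\delta$.

Let $Q_N$ be the upper left $W\times W$ block of $T_N\cdots T_1$. A solution of $H\psi=E\psi$ with $\psi_0=0$ has $\psi_{N+1}=Q_N\psi_1$. Its restriction to $[1,N]$ is mapped by $H_{[1,N]}-E$ to the vector equal to $-\psi_{N+1}$ on the last block and zero elsewhere. So, for $E$ outside the spectrum of $H_{[1,N]}$,
\[
(H_{[1,N]}-E)^{-1}(1,N)=-Q_N^{-1}.
\]
Passing to a submatrix does not increase singular values. Hence
\[
\|(H_{[1,N]}-E)^{-1}(N,1)\|=\sigma_W(Q_N)^{-1}\geq\sigma_W(T_N\cdots T_1)^{-1}.
\]
Insert this in \eqref{eq:main}, divide by $N$, and let $N\to\infty$. Fatou's lemma gives
\[
\int\Big(\frac1\xi-L_W(E)\Big)_+\m(dE)\leq\frac\delta{2\xi}.
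\]
Thus $\m\{L_W<1/(2\xi)\}\leq\delta$. Finally, $2\xi\leq\exp(C(\mu)\log^2(W/\delta))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loc}]
For (1), take $\delta=W^{-2}$ in Theorem \ref{thm:lyap} and use the Borel--Cantelli lemma.

For (2) we use \cite[Theorem 1]{MS}, which extends \cite{KLS}. For the model \eqref{eq:anderson} with $\Gamma$ connected, $\mu$ not a point mass and $\int|v|^s\,d\mu<\infty$, it states the following. Almost surely the spectrum is pure point, and every eigenpair $(E,\psi)$ satisfies $\limsup_{|n|\to\infty}|n|^{-1}\log\|\psi_n\|\leq-L_W(E)$. It remains to take for $\mathcal B$ the set in Theorem \ref{thm:lyap} with $\delta=W^{-p}$.
\end{proof}

\appendix

\section{Singular Value Estimates}

The first lemma shows that random phases prevent cancellation between the echoes of different sites. It relies on the same matrix $\Psi$ appearing on both sides, which is a consequence of the real symmetry of $H$.

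\begin{lemma}\label{lem:phases}
Let $\Psi\in\C^{W\times W}$, let $t_1,\dots,t_W\in\C$ satisfy $|t_j|\geq t>0$, and let $\zeta_1,\dots,\zeta_W$ be independent and uniform on the unit circle. For all $\theta,\theta'>0$,
\[
\E\,\Phi\big(\Psi^T\diag(\zeta_jt_j)\Psi,\theta'\big)\geq\rk(\Psi,\theta)\log\frac{t\theta^2}{W^2\theta'}.
\]
\end{lemma}

\begin{proof}
Let $X=\Psi^T\diag(\zeta_jt_j)\Psi$ and $k=\rk(\Psi,\theta)$. We may assume $k\geq1$. The squared moduli of the $k\times k$ minors of $\Psi$ sum to $\|\wedge^k\Psi\|_{HS}^2\geq\theta^{2k}$, and there are at most $W^{2k}$ minors. So some index sets $I_0,J$ of size $k$ satisfy $|\det\Psi_{I_0J}|\geq(\theta/W)^k$. By the Cauchy--Binet formula,
\[
\det X_{JJ}=\sum_{|I|=k}(\det\Psi_{IJ})^2\prod_{j\in I}\zeta_jt_j .
\]
This polynomial has degree at most one in each $\zeta_j$. Jensen's formula gives $\E\log|x+y\zeta_j|=\max(\log|x|,\log|y|)$. Applying it to one variable at a time shows that $\E\log|\det X_{JJ}|$ is at least the logarithm of the modulus of any coefficient. The coefficient indexed by $I_0$ gives
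\[
\E\log\|\wedge^kX\|\geq\E\log|\det X_{JJ}|\geq k\log(t\theta^2/W^2).
\]
The lemma follows from $\Phi(X,\theta')\geq\log\|\wedge^kX\|-k\log\theta'$.
\end{proof}

The second lemma is a stable form of Frobenius' rank inequality.

\begin{lemma}\label{lem:isotropic}
Let $M,S,U\in\C^{W\times W}$ have norm at most $\Lambda\geq1$. Let $\alpha,\beta\in(0,1]$ and $0<\theta\leq\alpha\beta^2/(32\Lambda^6)$. Then
\[
\rk(S^TMS,\alpha)+2\rk(SU,\beta)\leq\rk\big((SU)^TM(SU),\theta\big)+2\rk(S,\theta).
\]
\end{lemma}

\begin{proof}
Put $p=\rk(S^TMS,\alpha)$, $q=\rk(SU,\beta)$ and $r=\rk(S,\theta)$. Let $S'$ be the truncation of $S$ to its $r$ largest singular values. Then $\|S-S'\|\leq\theta$ and $\|S'\|\leq\Lambda$.

Since $\Lambda\theta\leq\beta/2$, the matrix $S'U$ has at least $q$ singular values above $\beta/2$. Let $Q'$ be the matrix whose columns are its top $q$ left singular vectors. Then $Q'=S'UZ$ with $\|Z\|\leq2/\beta$. These columns lie in the range of $S'$, so $q\leq r$. Complete them to an orthonormal basis of that range, forming a $W\times r$ matrix $Q$.

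Since $2\Lambda^2\theta\leq\alpha/2$, the matrix $S'^TMS'$ has at least $p$ singular values above $\alpha/2$. As $S'=Q(Q^*S')$, the matrix $Q^TMQ$ has at least $p$ singular values above $\alpha/(2\Lambda^2)$. We obtain $Q'^TMQ'$ from it by deleting $r-q$ rows and $r-q$ columns. By interlacing, $Q'^TMQ'$ has at least $p-2(r-q)$ singular values above the same level.

Because $Q'=S'UZ$, the matrix $(S'U)^TM(S'U)$ has at least $p-2(r-q)$ singular values above $\alpha\beta^2/(8\Lambda^2)$. It differs from $(SU)^TM(SU)$ by at most $2\Lambda^4\theta\leq\alpha\beta^2/(16\Lambda^2)$ in norm. Since $\alpha\beta^2/(16\Lambda^2)\geq\theta$, we conclude that
\[
\rk\big((SU)^TM(SU),\theta\big)\geq p-2(r-q).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.
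\bibitem{BGV} I.~Binder, M.~Goldstein and M.~Voda, \emph{On the sum of the non-negative Lyapunov exponents for some cocycles related to the Anderson model}, arXiv:1408.0538.
\bibitem{Bourgain} J.~Bourgain, \emph{A lower bound for the Lyapounov exponents of the random Schr\"odinger operator on a strip}, J. Stat. Phys. 153 (2013), 1--9; arXiv:1305.0176.
\bibitem{CKM} R.~Carmona, A.~Klein and F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987), 41--66.
\bibitem{CT} J.-M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.
\bibitem{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983), 207--218.
\bibitem{Damanik} D.~Damanik, \emph{Lyapunov exponents and spectral analysis of ergodic Schr\"odinger operators: a survey of Kotani theory and its applications}, arXiv:math-ph/0605054.
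\bibitem{DroginRBM} R.~Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.
\bibitem{Drogin} R.~Drogin, \emph{Quantitative Furstenberg theory for large transfer matrices}, arXiv:2608.22543.
\bibitem{GM} I.~Ya.~Goldsheid and G.~A.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys 44 (1989), 11--71.
\bibitem{Herman} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983), 453--502.
\bibitem{KLS} A.~Klein, J.~Lacroix and A.~Speis, \emph{Localization for the Anderson model on a strip with singular potentials}, J. Funct. Anal. 94 (1990), 135--155.
\bibitem{KS} S.~Kotani and B.~Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988), 403--429.
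\bibitem{MS} D.~Macera and S.~Sodin, \emph{Anderson localisation for quasi-one-dimensional random operators}, Ann. Henri Poincar\'e 23 (2022); arXiv:2110.00097.
\bibitem{Mahler} K.~Mahler, \emph{On some inequalities for polynomials in several variables}, J. London Math. Soc. 37 (1962), 341--344.
\bibitem{OAI} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint (2026), github.com/openai/math.
\bibitem{Schenker} J.~Schenker, \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. 290 (2009), 1065--1097.
\bibitem{SB} H.~Schulz-Baldes, \emph{Perturbation theory for Lyapunov exponents of an Anderson model on a strip}, Geom. Funct. Anal. 14 (2004), 1089--1117.
\bibitem{SS} M.~Shamis and T.~Spencer, \emph{Bounds on the Lyapunov exponent via crude estimates on the density of states}, arXiv:1407.6433.
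\bibitem{Yin} J.~Yin, \emph{The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume}, arXiv:2611.09776.
\end{thebibliography}

\end{document}
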